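\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[algoruled]{algorithm2e}
\usepackage{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\vbl}{\mathsf{var}}
\newcommand{\NP}{\mathbf{NP}}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{Exact Sampling through the Lopsided Lov\'asz Local Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give polynomial-time exact samplers and approximate counting algorithms for permutations, perfect matchings, Hamilton cycles and spanning trees that avoid a list of forbidden patterns. For arbitrary patterns in permutations and matchings, our condition is quadratic in the degree. This exponent is optimal, and the previous one was $786$. For patterns of bounded size and small overlap, the condition of the lopsided local lemma itself suffices, up to a constant factor. This covers Latin transversals, rainbow Hamilton cycles and graph packings. The same method samples $q$-colourings of $k$-uniform hypergraphs of degree $d$ whenever $q\ge48d^{2/k}$, which matches the known hardness bound up to a constant factor.
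\end{abstract}

\maketitle

\section{Introduction}

The Lov\'asz Local Lemma \cite{EL75} shows that unlikely and sparsely dependent ``bad'' events can all be avoided. Its symmetric condition is $ep(\Delta+1)\le1$, where $p$ bounds the probabilities of the events and $\Delta$ bounds the degree of their dependency graph. In the variable framework, where the events are determined by independent variables, the algorithm of Moser and Tardos \cite{MT10} finds an outcome avoiding them. Guo, Jerrum and Liu \cite{GJL19} asked when such an outcome can be \emph{sampled}. Their partial rejection sampling algorithm is exact. It is efficient when $p\Delta^2$ is small and dependent events intersect heavily. A bound on $p\Delta^2$ is unavoidable in general \cite{BGGGS19}. They raised two further problems. One was to remove the intersection assumption. The other was to leave the variable framework, for instance in order to sample permutations with forbidden patterns.

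The first problem has been solved. Following much intermediate work, including \cite{Moi19,WY24}, Liu, Wang, Yin, Zhang and Zhou \cite{LWYZZ26} obtained approximate counting and exact sampling when $4ep(\Delta+1)^2\le1$. Approximate samplers under asymmetric conditions were given by Achlioptas \cite{Ach26} and by Jain, Mizgerd and Pham \cite{JMP26}.

This paper is about the second problem. Existence is here guaranteed by the \emph{lopsided} local lemma. Erd\H{o}s and Spencer \cite{ES91} introduced it to show that an $n\times n$ array has a Latin transversal if no symbol fills more than a small constant times $n$ cells. The lemma applies to permutations, perfect matchings, Hamilton cycles and spanning trees \cite{LMS13}, and efficient search algorithms are known in these spaces \cite{HS17,AI16,HV20,Har21}. Much less is known about sampling. A permutation with forbidden single positions can be sampled by the algorithm for the permanent \cite{JSV04}. For general patterns with at most $k$ entries, He, Qiu and Sun \cite{HQS24} gave an approximate sampler for sufficiently large permutations when $pk^{518}\Delta^{786}$ is small. For uniform instances they improved the exponent of $\Delta$ to $32$.

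Even the exponent $2$ would miss the classical applications. In the Latin transversal problem $p$ is about $n^{-2}$ and $\Delta$ is of order $n^2$, so $p\Delta^2$ is enormous. However, most of these dependencies are between patterns that exclude each other. We show that in such instances the obstacle to sampling comes from patterns that overlap, and there are far fewer of those.

In our setting a configuration is a union of independent random permutations, perfect matchings, Hamilton cycles and spanning trees, of any sizes. A \emph{pattern} is a set of at most $k$ edges, and the corresponding bad event is that all of them are present. In each of the following cases we obtain an exact sampler with polynomial expected running time, and a fully polynomial randomised approximation scheme (FPRAS). The degrees of the polynomials are absolute constants.
\begin{itemize}
\item \emph{Arbitrary patterns in permutations and perfect matchings.} It suffices that $2000pk^2d^2\le1$, where each vertex lies in at most $d$ patterns (Theorem~\ref{thm:general}). One can always take $d\le\Delta+1$.
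\item \emph{Patterns with small overlap, in all four spaces.} The local lemma condition suffices, with a constant factor of slack per edge (Theorem~\ref{thm:overlap}). In particular, we sample and count Latin transversals when no symbol occurs more than $n/8000$ times. We obtain similar results for rainbow and properly coloured Hamilton cycles, graph packings, and disjoint rainbow spanning trees (Corollary~\ref{cor:list}).
\item \emph{Patterns on independent uniform variables.} It suffices that $12p\Delta+72pk^2\ell^2\le1$, where each variable--value pair lies in at most $\ell$ patterns (Theorem~\ref{thm:var}). Thus $\Delta$ enters only linearly. For $q$-colourings of $k$-uniform hypergraphs of degree $d$ we need $q\ge48d^{2/k}$, whereas the condition of \cite{LWYZZ26} needs $q$ of order $d^{2/(k-1)}$. The exponent $2/k$ matches the hardness result of Galanis, Guo and Wang \cite{GGW23}.
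\end{itemize}
Unless $\NP=\RP$, each of the three theorems becomes false if its hypothesis is relaxed by a large enough constant factor, already for $k=2$ (Theorem~\ref{thm:hard}). We know of no earlier polynomial-time sampler, even an approximate one, for Latin transversals or rainbow Hamilton cycles with linear multiplicities.

Latin transversals illustrate the algorithm. We impose the constraints one at a time. If the new constraint fails, then two chosen cells carry the same symbol, and we remove each of them by a swap with a random row. This creates a bias: a transversal is produced too rarely if undoing the swaps would violate an older constraint. To supply the missing probability, we occasionally take a transversal that needs no repair, \emph{plant} several violations in it by running swaps backwards, and then repair it along a different route. The planting probabilities are explicit, and the bias cancels exactly.

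Several ingredients come from earlier work. Constraints were inserted one at a time in \cite{WY24}. The exact sampler of \cite{LWYZZ26} already realises a signed identity by proposing its terms with their exact weights, and \cite{JMP26} uses a related signed flow. Sections~\ref{sec:signed} and~\ref{sec:time} give an abstract form of this idea, which also resembles the involution principle \cite{GM81}. Keeping the neighbours of a violated event while expanding over events at distance two is the $2$-tree expansion of \cite{LWYZZ26}, with roots in \cite{Alo91}. Switchings have long been used for exact sampling \cite{MW90}, and ours are versions of the resampling oracles in \cite{HS17,HV20,Har21}.

The new difficulty is that a switching alters a random distant part of the configuration, so no neighbourhood of a violation is independent of the rest. We deal with this by applying inclusion--exclusion jointly to the configuration and the random choice made by the switching. A distant pattern is then charged only in proportion to the chance that it is disturbed. The same device erases the knowledge that a variable \emph{avoids} some values while rarely changing that variable, and this yields the result on colourings.

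We have not optimised the constants or the running times, and we make no claim about arbitrary spaces with resampling oracles.

\section{Signed Rejection Sampling}\label{sec:signed}

Let $(\Omega,\mu)$ be a finite probability space with bad events $A_1,\dots,A_m$ of positive probability. For a set $S$ of bad events, let $\Omega_S$ be the event that none of them occurs. We write $S+B$ and $S-B$ for adding and removing one element. We use the lopsided local lemma in the form given by its usual inductive proof.

\begin{theorem}[Erd\H{o}s and Spencer \cite{ES91}]\label{thm:LLL}
Let $\sim$ be a graph on the bad events such that $\mu(B\cap\Omega_S)\le\mu(B)\mu(\Omega_S)$ whenever $S$ contains no neighbour of $B$. Suppose that numbers $x_B\in(0,1)$ satisfy $\mu(B)\le x_B\prod_{B'\sim B}(1-x_{B'})$ for all $B$. Then
\begin{equation}\label{eq:LLL}
\mu(\Omega_{S+B})\ge(1-x_B)\,\mu(\Omega_S)\qquad\text{for all $S$ and $B$.}
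\end{equation}
\end{theorem}

Fix numbers $x_B\in(0,1/2]$ satisfying \eqref{eq:LLL}. For $c\ge0$ and an event $E$ of positive probability, let $[c,E,S]$ be the measure $c\,\mu(\cdot\mid E)$ restricted to $\Omega_S$, without renormalising. Put $[c,S]=[c,\Omega,S]$. The total mass of a measure $\nu$ is denoted by $\norm{\nu}$.

The algorithm has $m$ stages. In stage $i$, write $A=A_i$ and $T=\{A_1,\dots,A_i\}$. The task is to turn a sample from $\mu(\cdot\mid\Omega_{T-A})$ into a sample from $\mu(\cdot\mid\Omega_T)$. We do so with a tree that rewrites the part where $A$ occurs as a signed sum of multiples of $[1,T]$.

\begin{definition}\label{def:tree}
A \emph{repair tree} is a rooted, finitely branching, possibly infinite tree. Each node $\tau$ has a sign and a non-negative measure $\nu_\tau$ on a finite set. The root is positive and has measure $[\mu(A),A,T-A]$. Every node is of one of five kinds.
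\begin{description}
\item[Exit] There are no children, and $\nu_\tau=[c_\tau,T]$.
\item[Test] Here $\nu_\tau=[c,S]$, and an event $B\in T\setminus S$ is specified. The \emph{pass} child has measure $[c,S+B]$ and the \emph{hit} child has measure $[c\mu(B),B,S]$.
\item[Drop] There are a \emph{pass} child $\tau_0$, a \emph{hit} child $\tau_1$ and a \emph{dropped event}. The restriction of $\nu_{\tau_0}$ to that event is $\nu_{\tau_1}$, and its restriction to the complement is $\nu_\tau$. Thus $\nu_\tau=\nu_{\tau_0}-\nu_{\tau_1}$.
\item[Split] The children carry the restrictions of $\nu_\tau$ to the classes of a partition.
\item[Move] There is one child $\tau'$. A random \emph{forward map} carries $\nu_\tau$ to $\nu_{\tau'}$, and a random \emph{backward map} carries $\nu_{\tau'}$ to $\nu_\tau$.
\end{description}
The hit child of a drop has the opposite sign to its parent. All other children inherit the sign. A hit child or a child of a split may be omitted if its measure is zero.
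\end{definition}

We also put \emph{weights} on the edges of the tree. Every test or drop has a \emph{rate} $y\in(0,1)$, and the edges to its hit and pass children have weights $y$ and $1-y$. A test of $B$ has rate $x_B$. The weights at a split form a probability distribution on its classes, and the weight at a move is $1$. Let $\theta_\tau$ be $x_A$ times the product of the weights on the path from the root to $\tau$. Let $h_\tau$ be the number of hits on this path, counting the root as a hit. Throughout, $\gamma=0.95$.

\begin{condition}\label{cond:main}
Every exit $\tau$ satisfies $c_\tau\le\gamma^{h_\tau}\theta_\tau$.
\end{condition}

A \emph{proposal} is a random descent in the tree, independent of the current sample. It enters the root with probability $x_A$ and then chooses children according to the weights. It is abandoned with probability $1-\gamma$ on entering any hit, and always on choosing an omitted child. So it survives to a node $\tau$ with probability $\gamma^{h_\tau}\theta_\tau$.

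\begin{algorithm}[htbp]
\caption{Signed Rejection Sampling}\label{alg:main}
Draw $X$ from $\mu$. For $i=1,\dots,m$, perform the following steps in the repair tree of stage $i$. Then output $X$.
\begin{enumerate}[itemsep=0.4em,topsep=0.5em,rightmargin=2em]
\item If $A_i$ occurs, put a token on the root. Otherwise run a proposal, and if it survives to a negative exit $\tau$, put the token there with probability $c_\tau/(\gamma^{h_\tau}\theta_\tau)$. If no token is placed, the stage ends.
\item While the token is on a negative node, do the following. If the parent is a drop and the dropped event occurs, pass the token to the other child of that drop. Otherwise pass it to the parent, applying the backward map to $X$ if the parent is a move.
\item While the token is not on an exit, pass it to a child. At a test or split, take the child that contains $X$. At a drop, take the pass child. At a move, apply the forward map to $X$.
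\end{enumerate}
\end{algorithm}

A tree without drops has no negative nodes, and then Algorithm~\ref{alg:main} only resamples and tests. This is the situation for the extremal instances of \cite{GJL19}.

The tree is never built in full, since a node can be represented by the path leading to it. We call a family of repair trees \emph{efficient} if it has two properties. First, every node $\tau$ has depth less than $\Lambda h_\tau$, where $\Lambda$ is polynomial in the input size. Second, drawing from $\mu$ takes expected polynomial time, and each step of the proposal or the token at $\tau$ takes expected time polynomial in the input size and $h_\tau$.

\section{Correctness and expected running time of Algorithm~\ref{alg:main}}\label{sec:time}

In Lemma~\ref{lem:mass} and Theorem~\ref{thm:main} we assume \eqref{eq:LLL}, and that the repair trees are efficient and satisfy Condition~\ref{cond:main}.

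\begin{lemma}\label{lem:mass}
Every node $\tau$ satisfies $\norm{\nu_\tau}\le\gamma^{h_\tau}\theta_\tau\,\mu(\Omega_T)$.
\end{lemma}

\begin{proof}
The nodes with a given number of hits have bounded depth, so we may use downward induction on the depth. For exits the claim is Condition~\ref{cond:main}. Let $\tau$ be a test or drop with rate $y$ and pass child $\tau_0$. Then $\norm{\nu_\tau}\le\norm{\nu_{\tau_0}}/(1-y)$. For a test this is \eqref{eq:LLL}, and for a drop it follows from $\nu_\tau\le\nu_{\tau_0}$. Since $\theta_{\tau_0}=(1-y)\theta_\tau$, the claim for $\tau_0$ implies the claim for $\tau$. At a split or move, sum the claim over the children.
\end{proof}

\begin{theorem}\label{thm:main}
Algorithm~\ref{alg:main} runs in expected polynomial time. Its output has exactly the distribution $\mu$ conditioned on avoiding all bad events. Moreover, there is an FPRAS for the probability of avoiding them.
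\end{theorem}

\begin{proof}
Suppose inductively that a stage starts with $X\sim\mu(\cdot\mid\Omega_{T-A})$, and put $Z=\mu(\Omega_{T-A})$. The numbers $\theta_\tau$ at any fixed depth sum to at most $1$. Hence
\begin{equation}\label{eq:level}
\sum_{\tau:\,h_\tau=h}\gamma^{h_\tau}\theta_\tau\le\Lambda h\gamma^h .
\end{equation}
Regard the $\nu_\tau$ together as one measure $\nu$ on pairs $(\tau,X)$. It is finite by Lemma~\ref{lem:mass} and \eqref{eq:level}. Let $\sigma$ be its restriction to the root and the negative exits, and let $\nu^+$ be its restriction to the positive exits. Step~(1) places the token according to the subprobability measure $\sigma/Z$.

Let $P$ be the transition kernel of the token, which is removed after reaching a positive exit. We claim that
\begin{equation}\label{eq:balance}
\nu=\sigma+\nu P .
\end{equation}
Nothing flows into the root or a negative exit. Every other node receives exactly its own measure, as Definition~\ref{def:tree} shows in each case.
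\begin{itemize}
\item A positive child of a test, split or move receives it from its parent.
\item A positive pass child of a drop receives it from its parent and its sibling together.
\item A positive hit child of a drop receives it from its sibling, on the dropped event.
\item A negative test, split or move receives it from its children.
\item A negative drop receives it from its pass child, off the dropped event.
\end{itemize}

Iterating \eqref{eq:balance} gives $g:=\sum_{j\ge0}\sigma P^j\le\nu$. So the expected number of visits of the token to $\tau$ is at most $\norm{\nu_\tau}/Z\le\gamma^{h_\tau}\theta_\tau$. The proposal obeys the same bound. By \eqref{eq:level} and efficiency, the stage takes expected polynomial time.

In particular the token stops almost surely, so $g$ has mass $\norm\sigma$ on the positive exits. Taking total masses in \eqref{eq:balance} gives $\norm\nu=\norm\sigma+\norm\nu-\norm{\nu^+}$, that is, $\norm{\nu^+}=\norm\sigma$. Since $g\le\nu$, it follows that $g=\nu$ on the positive exits. Including the case in which no token is placed, the law of $X$ after the stage is
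\[
\frac1Z\Big(1-\sum_{\text{negative exits}}c_\tau+\sum_{\text{positive exits}}c_\tau\Big)\,[1,T].
\]
This is a probability measure proportional to $[1,T]$, so it equals $\mu(\cdot\mid\Omega_T)$.

Finally, $\mu(\Omega_T)/\mu(\Omega_{T-A})$ is the probability that $A_i$ does not occur at the start of stage $i$, and it is at least $1/2$. Estimate each of these $m$ ratios from its own $O(m/\varepsilon^2)$ independent runs. By Chebyshev's inequality, the product of the estimates has relative error at most $\varepsilon$ with probability at least $3/4$.
\end{proof}

All our trees have the following shape. Certain nodes with measure $[c,S]$ are called \emph{clean}. A clean node is an exit if $S=T$. Otherwise it tests the first event of $T\setminus S$, and its pass child is clean. There are no other tests or exits. A \emph{phase} is a part of a path that starts at the root or at the hit child of a test, and ends at the next clean node. During a phase the set $S$ can only shrink. Each hit is caused by a bad event, which we call a \emph{pivot}.

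Consider a phase leading from a clean node $[c,S]$ to a clean node $[c',S']$, and let $\vartheta$ be the product of the weights between them. For the first phase take $[c,S]=[1,T-A]$ and include $x_A$ in $\vartheta$. Let $\mathcal R$ consist of $S\setminus S'$ and the first pivot of the phase. The \emph{ratio} of the phase is
\[
\frac{c'}{c\,\vartheta}\prod_{B\in\mathcal R}(1-x_B)^{-1}.
\]

\begin{lemma}\label{lem:phase}
If every phase with $t$ hits has ratio at most $\gamma^t$, then Condition~\ref{cond:main} holds.
\end{lemma}

\begin{proof}
Fix an exit $\tau$. The only weights on its path that are not counted in some $\vartheta$ are the factors $1-x_B$ of passed tests. Such a test adds $B$ to $S$. Charge it to the latest phase in which $B$ left $S$. If there is none, then $B=A$, and we charge the first phase. A phase is charged only for members of its set $\mathcal R$, and at most once for each. Hence $c_\tau/\theta_\tau$ is at most the product of the ratios.
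\end{proof}

From now on an outcome $X$ is a set, either of literals or of edges. A set $M$ is \emph{feasible} if some outcome contains it, and we identify $M$ with the event $M\subseteq X$. The bad events are non-empty feasible sets called \emph{patterns}, and they are listed in the input. We may assume that no pattern contains another.

Within a phase we keep a set $M$ known to be contained in $X$. Whenever $M$ grows we \emph{tidy}: the node is omitted if $M$ contains a pattern of $S$, and otherwise every $B$ with $M\cup B$ infeasible is deleted from $S$. The omitted nodes have measure zero, and the deletions change no measure. All unspecified choices are made in a fixed order.

\section{The Variable Framework}\label{sec:var}

We begin with independent variables, where the construction is simplest. Variable $v$ is uniform on a set of $q_v$ values. A \emph{literal} is a variable--value pair, and $\vbl(B)$ is the set of variables in a set $B$ of literals.

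\begin{theorem}\label{thm:var}
Suppose that every pattern has at most $k$ literals, has probability at most $p$, and shares a variable with at most $\Delta$ other patterns. Suppose that every literal lies in at most $\ell$ patterns. If
\[
12\,p\Delta+72\,pk^2\ell^2\le1,
\]
then assignments avoiding all patterns can be sampled exactly uniformly in expected polynomial time, and their number has an FPRAS.
\end{theorem}

Put $N=2\Delta+12k^2\ell^2$ and $x_B=x=1/N$. The hypothesis says that $6pN\le1$. Since $(1-x)^{N-1}\ge1/e$, Theorem~\ref{thm:LLL} gives \eqref{eq:LLL}.

Let $d_v$ be the number of patterns involving $v$. Then $d_v\le q_v\ell$, and $xd_v\le x(\Delta+1)\le1/2$. For a set $L$ of literals, let $L_v$ be its literals on $v$, and put $\alpha_v(L)=|L_v|/q_v$. Thus
\begin{equation}\label{eq:load}
\alpha_v(L)\,d_v\le\ell\,|L_v| .
\end{equation}
Say that a pattern $B$ is \emph{near} $L$ if $B\cap L\ne\emptyset$ or $\sum_{v\in\vbl(B)}\alpha_v(L)>1/2$. By \eqref{eq:load} these sums add up, over all patterns, to at most $\ell|L|$. So at most $3\ell|L|$ patterns are near $L$.

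A \emph{state} $(c,M,L,S)$ stands for the measure $[c,E,S]$, where $E$ is the event that $M\subseteq X$ and $L\cap X=\emptyset$. It is clean if $M=L=\emptyset$. Let $K$ be the set of patterns sharing a literal with some pivot of the current phase so far, and let $F$ be the union of the patterns in $K$. We maintain the following invariant:
\begin{quote}
$M$ is a union of pivots of the phase, $L\subseteq F$, and no pattern of $S$ is near $L$.
\end{quote}
It implies that any $B\in S$ sharing no variable with $M$ satisfies
\begin{equation}\label{eq:two}
\mu(B\mid E)=\mu(B)\prod_{v\in\vbl(B)}\big(1-\alpha_v(L)\big)^{-1}\le2p .
\end{equation}
At a state that is not clean, use the first of the following rules that applies.

\smallskip\noindent\emph{Rule 1: some $B\in S\setminus K$ is near $F$.}
Drop $B$ with rate $x$. The pass child is $(c,M,L,S-B)$ and the hit child is $(c\mu(B\mid E),M\cup B,L,S-B)$. As $B$ is consistent with $M$ and shares no literal with it, \eqref{eq:two} applies.

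\smallskip\noindent\emph{Rule 2: $M\neq\emptyset$.}
Let $J$ be the set of literals outside $M$ that belong to patterns of $S\cap K$. It is disjoint from $L$ and involves no variable of $M$. Split according to $G=X\cap J$. This multiplies $c$ by $\pi(G):=\mu(X\cap J=G\mid E)$. Give the class $G$ the weight
\begin{equation}\label{eq:tilt}
\frac{\pi(G)}{Z_J}\prod_{v\in\vbl(G)}(1-x)^{-d_v},
\end{equation}
where $Z_J$ is the normalising constant. This is a product distribution over the variables, so it is easy to sample.

Omit the class if $\pi(G)=0$ or $M\cup G$ contains a pattern of $S$. In the other classes no pattern of $S\cap K$ can occur. The patterns of $S\setminus K$ are not near $F$, and $M\cup G\subseteq F$, so those involving a variable of $M\cup G$ cannot occur either. Delete both kinds from $S$. Now make a move that resamples the variables of $M\cup G$ uniformly. Its backward map restores their values. In the new state $M$ is empty, and $L$ consists of the literals of the old $L\cup J$ on the variables that were not resampled. No remaining pattern is near $F$, so the invariant holds.

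\smallskip\noindent\emph{Rule 3: $M=\emptyset$ and $L_v\ne\emptyset$ for some $v$.}
Put $\alpha=\alpha_v(L)$. Make a move that attaches an independent coin with heads probability $\alpha$. For each $B\in S$ involving $v$ in turn, drop the event ``the coin shows heads and $B$ occurs'' with rate $\alpha x$. At a hit the coin is determined, and a move that forgets it leads to the state
\[
\big(c\,\alpha\,\mu(B\mid E),\,B,\,L,\,S'\big).
\]
Here $S'$ is $S$ without the patterns treated so far, including the new pivot $B$.

If all these drops pass, then on heads the variable $v$ is constrained only by $L_v$. Make a move that, on heads, redraws $v$ uniformly from $L_v$, and then forgets the coin. No pattern of $S$ contains a literal of $L_v$, so the result is $(c,\emptyset,L\setminus L_v,S)$. The backward map declares heads exactly when $X$ meets $L_v$, and in that case redraws $v$ uniformly outside $L_v$.

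\begin{proof}[Proof of Theorem~\ref{thm:var}]
Consider a phase with $t$ hits, and put $u=k^2\ell^2t$. We have $|K|\le k\ell t$ and $|F|\le k^2\ell t$, so at most $3u$ patterns are near $F$. A pattern that contributes to $J$ leaves $S$. Hence the sets $J$ of the phase have total size at most $k^2\ell t$. We bound the contributions to the ratio one by one.
\begin{itemize}
\item Each hit contributes at most $2p/x$, by \eqref{eq:two}.
\item The passes in Rule~1 contribute at most $(1-x)^{-3u}$.
\item The passes in one use of Rule~3 contribute at most $(1-\alpha x)^{-d_v}\le(1-x)^{-\alpha d_v}\le(1-x)^{-\ell|L_v|}$. The literals of $L_v$ leave $L$ before Rule~3 is used again, either directly or through Rule~2. Literals enter $L$ only through the sets $J$. So the total is at most $(1-x)^{-u}$.
\item A pattern of $\mathcal R$ is near $F$, or shares a variable with a pivot, or involves a variable of some $G$. The first two kinds contribute at most $(1-x)^{-3u-\Delta t}$. The contribution of the third kind is cancelled by the products in \eqref{eq:tilt}.
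\item What remains of each split is $Z_J$. Every $v\in\vbl(J)$ lies in a pattern of $S$, so $\alpha_v(L)\le1/2$. Also $(1-x)^{-d_v}\le1+2xd_v$. By \eqref{eq:load},
\[
Z_J=\prod_{v\in\vbl(J)}\Big(1+\frac{\alpha_v(J)}{1-\alpha_v(L)}\big((1-x)^{-d_v}-1\big)\Big)\le e^{4x\ell|J|}.
\]
These factors contribute at most $(1-x)^{-4u}$ in total.
\end{itemize}
Since $11u+\Delta t\le(N-1)t$, the ratio is at most $(2epN)^t\le(e/3)^t\le\gamma^t$.

The same counts apply to any initial part of a phase. With $t$ hits it uses the three rules at most $3u$, $t$ and $k^2\ell t$ times, and each use adds at most $m+2$ nodes. At most $m$ tests separate consecutive phases. All probabilities are explicit rationals whose length is polynomial in the input size and the depth. So the trees are efficient, and Lemma~\ref{lem:phase} and Theorem~\ref{thm:main} finish the proof.
\end{proof}

\section{Beyond the Variable Framework}\label{sec:blocks}

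A \emph{block} is a graph with a uniformly random subgraph of one of four types:
\begin{itemize}
\item a \emph{permutation block} has a perfect matching of $K_{n,n}$;
\item a \emph{matching block} has a perfect matching of $K_{2n}$;
\item a \emph{cycle block} has a Hamilton cycle of the complete directed graph on $n\ge3$ vertices;
\item a \emph{tree block} has a spanning tree of $K_n$.
\end{itemize}
The input consists of vertex-disjoint blocks, whose types and sizes may differ, and a list of patterns. The outcome $X$ is the union of independent choices in the blocks. A pattern may have edges in several blocks.

Write $V(M)$ for the set of endpoints of the edges in $M$. Note that a union of vertex-disjoint feasible sets is feasible. Let $V^\circ(M)$ be defined like $V(M)$, except that in cycle blocks only the tails of edges are included.

In a block of one of the first three types, a feasible set of $s$ edges has probability $1/(r_0r_1\cdots r_{s-1})$, where respectively
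\begin{equation}\label{eq:r}
r_j=n-j,\qquad r_j=2n-1-2j,\qquad r_j=\max\{n-1-j,1\}\qquad(0\le j<n).
\end{equation}

\begin{lemma}\label{lem:switch}
Let $M$ be feasible. Let $f\in M$ lie in a permutation, matching or cycle block containing $s$ edges of $M$. There are a set $R$ of $r_{s-1}$ vertices of this block and a bijection $(X,b)\mapsto Y$ from $\{X:M\subseteq X\}\times R$ to $\{Y:M-f\subseteq Y\}$ such that, for every pattern $B$ vertex-disjoint from $M$,
\[
B\subseteq Y\quad\Longleftrightarrow\quad B\subseteq X\ \text{ and }\ b\notin V^\circ(B).
\]
The bijection and its inverse are computable in polynomial time.
\end{lemma}

\begin{proof}
Write $f=uv$. In a permutation or matching block, let $R$ be the set of neighbours of $u$ not covered by $M-f$. If $b=v$, put $Y=X$. Otherwise let $b'$ be the partner of $b$ in $X$, and replace $uv,bb'$ by $ub,vb'$. To invert, read off $b$ and $b'$ as the partners of $u$ and $v$ in $Y$.

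In a cycle block, let $f$ be directed from $u$ to $v$. If $s=n$, take $R=\{u\}$ and $Y=X$. Otherwise $M-f$ partitions the block into $n-s+1$ directed paths, counting isolated vertices. Let $\Pi$ be the path starting at $v$, and let $R$ consist of the last vertices of the other $n-s$ paths. Cut $\Pi$ out of the cycle and reinsert it directly after $b$. If $b=u$, nothing changes. To invert, read off $b$ as the predecessor of $v$ in $Y$, and put $\Pi$ back after $u$.

In all cases, if $Y=X$ then $b\in V(M)$. If $Y\ne X$, then every added edge meets $V(M)$. So does every removed edge, except possibly the edge of $X$ at $b$ (leaving $b$, in a cycle block), which is always removed. The equivalence follows.
\end{proof}

\begin{lemma}\label{lem:tree}
Let $M$ be a forest in a tree block. Then $\mu(M)\le\prod_{f\in M}\mu(f)$. Moreover, the event $M\subseteq X$ is independent of the subgraph that $X$ induces outside $V(M)$.
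\end{lemma}

\begin{proof}
By the generalised Cayley formula (see \cite{LMS13}), $\mu(M)$ is $n^{-|M|}$ times the product of the orders of the components of $M$. In particular $\mu(f)=2/n$. A component with $j$ edges has order $j+1\le2^j$, which gives the first claim. The formula also gives $\mu(M\cup M')=\mu(M)\mu(M')$ for every edge set $M'$ vertex-disjoint from $M$. The second claim follows by inclusion--exclusion.
\end{proof}

Thus in a tree block we can pass from $\mu(\cdot\mid M)$ to $\mu$, or back, by keeping the subgraph induced outside $V(M)$ and redrawing the rest from the appropriate conditional distribution. This amounts to drawing a uniform spanning tree after some deletions and contractions, which Wilson's algorithm \cite{Wil96} does in expected polynomial time.

Given a pattern $B$, repeated use of this operation and of Lemma~\ref{lem:switch} turns a sample from $\mu(\cdot\mid B)$ into a sample from $\mu$. It creates no pattern vertex-disjoint from $B$. We recover the known fact that Theorem~\ref{thm:LLL} applies when $\sim$ joins distinct patterns sharing a vertex.

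A \emph{state} is now a triple $(c,M,S)$ standing for $[c,M,S]$. It is clean if $M=\emptyset$. Our repair trees are built from three operations, each followed by tidying.

\smallskip\noindent\emph{Dropping a pattern $B\in S$.}
The pass child is $(c,M,S-B)$. The hit child is $(c\mu(B\mid M),M\cup B,S-B)$, with pivot $B$.

\smallskip\noindent\emph{Revealing a set $U$ of vertices} in permutation and matching blocks.
Split according to the set $G$ of edges of $X$ that meet $U$. The child for $G$ is $(c\mu(G\mid M),M\cup G,S)$, and its weight is $\mu(G\mid M)$. This split contributes a factor $1$ to the ratio of the phase.

\smallskip\noindent\emph{Releasing an edge $f\in M$.}
This is allowed only when every pattern of $S$ is vertex-disjoint from $M$. If $f$ lies in a tree block, let $M'$ be the part of $M$ in that block. The redrawing described above is then a move to $(c,M\setminus M',S)$.

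In the other blocks, take $R$ from Lemma~\ref{lem:switch}, and make a move that attaches an independent uniform $b\in R$. The condition $X\in\Omega_S$ says that none of the events
\[
E_{z,B}=\{b=z\text{ and }B\subseteq X\},\qquad z\in R,\ B\in S,
\]
occurs. Drop, one after another, those with $z\in V^\circ(B)$. We call these drops \emph{probes}. If all probes pass, the remaining events are avoided exactly when $Y\in\Omega_S$. So the bijection of Lemma~\ref{lem:switch} is a move to $(c,M-f,S)$.

At the hit child of the probe $E_{z,B}$ we know that $b=z$. A move that forgets $b$ leads to
\begin{equation}\label{eq:probe}
\big(c\,\mu(B\mid M)/|R|,\ M\cup B,\ S'\big).
\end{equation}
Here $S'$ is $S$ without the patterns $B'$ for which $E_{z,B'}$ has been dropped, including the new pivot $B$. In this case the release has \emph{failed}, and $f$ stays in $M$. Every pattern of $S\setminus S'$ contains the vertex $z$ of the pivot.

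\section{Running Time Analysis beyond the Variable Framework}\label{sec:analysis}

We now give two ways to schedule these operations and choose their rates. Every single step takes expected time polynomial in the input size and the depth, as in Section~\ref{sec:var}. In each proof we shall see that a phase, or an initial part of one, uses polynomially many operations per hit. Hence the trees are efficient, and by Lemma~\ref{lem:phase} and Theorem~\ref{thm:main} it remains to verify \eqref{eq:LLL} and to bound the ratios.

\subsection{Patterns with small overlap}

For a set $B$ of edges, put $w(B)=\prod_{f\in B}20\mu(f)$. For a pattern $B$ and a feasible set $M$, put
\[
w_M(B)=\max\{w(B\setminus F):\ \emptyset\ne F\subseteq B\cap M,\ F\ne B\},
\]
where the maximum of the empty set is $0$. This measures how likely $B$ is to be completed once a part of it inside $M$ is present.

\begin{theorem}\label{thm:overlap}
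Consider blocks of any of the four types, with $\mu(f)\le1/200$ for every edge $f$. Suppose that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\sum_{B:\,v\in V(B)}w(B)\le1/10$ for every vertex $v$;
\item $\sum_Bw_M(B)\le|M|/10$ for every feasible set $M$.
\end{enumerate}
Then outcomes avoiding all patterns can be sampled exactly uniformly in expected polynomial time, and their number has an FPRAS.
\end{theorem}

Hypothesis (a) is a local lemma condition with constant slack per edge. Hypothesis (b) involves only patterns that share an \emph{edge} with $M$. The algorithm does not need to check it.

\begin{proof}
We use two numerical facts. First,
\begin{equation}\label{eq:concave}
1-y\ge0.9^{10y}\qquad(0\le y\le1/10).
\end{equation}
Second, in a block of one of the first three types,
\begin{equation}\label{eq:spread}
\prod_{j<s}\frac{r_0}{r_j}\le3^s\qquad(s\le n).
\end{equation}
The factors are non-decreasing in $j$, so it is enough to check $s=n$. By \eqref{eq:r} that product is at most $2n\cdot n^n/n!\le2ne^n$. This is at most $3^n$, because the bound on $\mu(f)$ forces $n\ge100$.

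Put $x_B=w(B)$. By \eqref{eq:spread} and Lemma~\ref{lem:tree}, $\mu(B)\le(3/20)^{|B|}x_B$. By (a) and \eqref{eq:concave}, $\prod_{B'\sim B}(1-x_{B'})\ge0.9^{2|B|}$. So \eqref{eq:LLL} holds.

At a state with $M\neq\emptyset$, proceed as follows.
\begin{enumerate}
\item If some $B\in S$ shares a vertex with $M$, drop it with rate $w(B\setminus M)$.
\item Otherwise release an edge $f\in M$, giving the probe $E_{z,B}$ the rate $\mu(f)w(B)$.
\end{enumerate}
Tidying ensures that $B\setminus M\ne\emptyset$, so all rates are at most $1/10$.

Consider a phase with $t$ hits. Let $M^*$ be the union of its pivots, and put $s=|M^*|$. When a release starts, all pivots found since the previous release started (or since the phase began) lie in $M$. All later pivots belong to the current $S$, so they are vertex-disjoint from $M$. It follows that $M^*$ is a vertex-disjoint union of feasible sets, and is therefore feasible. It also follows that no edge enters $M$ twice. Each pivot brings a new edge, so $t\le s$. Each release either removes an edge or fails, so there are at most $2s$ releases. There are at most $m$ drops in step~(1).

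\emph{Hits.} Fix a block that is not a tree block, and number the edges of $M^*$ in it as $0,1,2,\dots$ in order of entry. Write each factor $\mu(B\mid M)$ as a product of conditional probabilities of single edges. When edge $j$ enters, $M$ has at most $j$ edges in the block, so its conditional probability is at most $1/r_j$. Its factor in the rate is $20/r_0$. By \eqref{eq:spread}, these factors together contribute at most $3/20$ per edge. In a tree block, the conditional probabilities between consecutive releases in that block multiply to $\mu(M')$, where $M'$ is the forest released. By Lemma~\ref{lem:tree} they contribute at most $1/20$ per edge.

A failed release has a further factor $1/|R|$ in \eqref{eq:probe}, against $\mu(f)=1/r_0$ in its rate. Its pivot has a new edge in the block of $f$. If $j$ is the number of the first such edge, then $|R|\ge r_j$. Different failed releases give different edges. By \eqref{eq:spread} again, these further factors contribute at most $3^s$. Altogether the hits contribute at most $(9/20)^s$.

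\emph{Passes and $\mathcal R$.} A pattern dropped in step~(1) meets $V(M^*)$, and it is dropped there only once. Its rate is either $w(B)$ or at most $w_{M^*}(B)$. By (a) and (b), these rates sum to at most $2s/10+s/10$. The rates of the probes in one release sum to at most
\[
\frac1{r_0}\sum_{z\in R}\ \sum_{B:\,z\in V(B)}w(B)\le\frac1{10},
\]
so all releases give at most $2s/10$. Every pattern of $\mathcal R$ meets $V(M^*)$, so $\sum_{B\in\mathcal R}x_B\le2s/10$.

These sums total at most $7s/10$. By \eqref{eq:concave}, the ratio of the phase is at most
\[
\big(0.45\cdot0.9^{-7}\big)^s\le0.941^s\le\gamma^t.\qedhere
\]
\end{proof}

\subsection{Arbitrary patterns}

Without (b), a pattern overlapping a pivot may be too likely to be dropped. We keep such patterns in $S$, drop the patterns around them, and only then reveal their vertices. There is a second difficulty. If $M$ fills much of a block, then even patterns vertex-disjoint from $M$ become much more likely. An averaging argument shows that few patterns are affected in this way.

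\begin{theorem}\label{thm:general}
Consider permutation and matching blocks of arbitrary sizes. Suppose that every pattern has at most $k$ edges and probability at most $p$, and that every vertex lies in at most $d$ patterns. If
\[
2000\,pk^2d^2\le1,
\]
then outcomes avoiding all patterns can be sampled exactly uniformly in expected polynomial time, and their number has an FPRAS.
\end{theorem}

Let block $a$ have $2n_a$ vertices. A subscript $a$ on a set of edges or vertices denotes its part in that block. For such a set $U$, put
\[
\kappa(B,U)=\sum_a\frac{|B_a|\,|U_a|}{n_a}.
\]
In this subsection, a pattern $B$ is \emph{near} a vertex set $U$ if $V(B)\cap U\ne\emptyset$ or $\kappa(B,U)>1/4$.

\begin{lemma}\label{lem:near}
At most $5d|U|$ patterns are near a vertex set $U$. If a pattern $B$ is vertex-disjoint from a feasible set $M$ and $\kappa(B,M)\le3/8$, then $\mu(B\mid M)\le e\,\mu(B)$.
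\end{lemma}

\begin{proof}
Counting incidences in block $a$ gives $\sum_B|B_a|\le n_ad$. Hence $\sum_B\kappa(B,U)\le d|U|$, and at most $4d|U|$ patterns have $\kappa(B,U)>1/4$. At most $d|U|$ patterns meet $U$.

For the second claim, consider a block with $n=n_a$, $i=|B_a|\ge1$ and $j=|M_a|\ge1$. Its contribution to $\mu(B\mid M)/\mu(B)$ is $\prod_{l<i}r_l/r_{l+j}$, and the other blocks contribute $1$. We have $l+j\le ij\le3n/8$, and in particular $n\ge3$. For both types of block, \eqref{eq:r} gives
\[
\frac{r_l}{r_{l+j}}\le1+\frac{j}{n-l-j-1/2}\le1+\frac{24j}{11n}.
\]
Thus $\mu(B\mid M)/\mu(B)\le\exp\big(\tfrac{24}{11}\kappa(B,M)\big)\le e$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Put $x_B=x=1/(242k^2d^2)$. A pattern has at most $2kd$ neighbours, and $p\le x/e\le x(1-x)^{2kd}$. So \eqref{eq:LLL} holds.

Let $Q$ be the set of vertices of the pivots of the current phase so far. Let $K$ be the set of all patterns near $Q$, and let $W$ be the set of their vertices. These sets grow during the phase, and $Q\subseteq W$. At a state with $M\ne\emptyset$, use the first step that applies.
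\begin{enumerate}
\item If some $B\in S\setminus K$ is near $W$, drop it with rate $x$.
\item If $S\cap K\ne\emptyset$, reveal all vertices of the patterns in $S\cap K$.
\item Release an edge of $M$, giving each probe the rate $x/|R|$.
\end{enumerate}
After step~(2), every pattern of $S\cap K$ is either contained in $M$ or inconsistent with it. So tidying either omits the node or empties $S\cap K$. Every edge of $M$ has an endpoint in $W$. When step~(3) is reached, no pattern of $S$ is near $W$. A pattern of $S$ sharing a vertex with $M$ would contain an edge of $M$, since it is consistent with $M$, and so it would meet $W$. Hence the release is allowed.

We claim that $\mu(B\mid M)\le ep$ whenever a pattern $B$ is dropped or probed. At a probe, $B$ is vertex-disjoint from $M$ and $\kappa(B,M)\le\kappa(B,W)\le1/4$, so Lemma~\ref{lem:near} applies.

Now consider step~(1). A reveal or a successful release is followed directly by a release or by the end of the phase. Therefore $M=M_0\cup M_1$, where $M_0$ is the value of $M$ at the start of the latest release, which failed, and $M_1$ is the union of the pivots found since. If there has been no release in this phase, take $M_0=\emptyset$. The pattern $B$ was in $S$ at that release, so it is vertex-disjoint from $M_0$ and $\kappa(B,M_0)\le1/4$. Since $B\notin K$, it is vertex-disjoint from $M_1$, and $\kappa(B,M_1)\le\kappa(B,Q)/2\le1/8$. Lemma~\ref{lem:near} proves the claim. So each hit contributes at most $ep/x$ to the ratio.

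Consider a phase with $t$ hits, and put $u=k^2d^2t$. By Lemma~\ref{lem:near}, at its end we have
\[
|Q|\le2kt,\qquad|K|\le10kdt,\qquad|W|\le20k^2dt,
\]
and at most $100u$ patterns are near $W$.

At most $|W|$ edges enter $M$ during the phase. Indeed, each entering edge covers a vertex $z\in W$ that was uncovered and belonged to the first pivot or to a pattern of $S$. The vertex $z$ stays covered until this edge is released. From then on it lies in no pattern of $S$, so it cannot play this role again in the phase.

We can now count. There are at most $100u$ passes in step~(1), and at most $t$ reveals. There are at most $|W|+t$ releases. Each has at most $d|R|$ probes, whose passes contribute at most $(1-x/|R|)^{-d|R|}\le(1-x)^{-d}$. So the releases contribute at most $(1-x)^{-21u}$. Finally, a pattern of $\mathcal R$ is near $W$ or contains the other endpoint of an edge that entered $M$. Hence $|\mathcal R|\le100u+d|W|\le120u$. The ratio of the phase is at most
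\[
(ep/x)^t(1-x)^{-241u}\le\big(242e^2pk^2d^2\big)^t\le0.9^t\le\gamma^t.\qedhere
\]
\end{proof}

\section{Applications of Algorithm~\ref{alg:main}}

\subsection{Latin transversals and other forbidden pairs}

For patterns with two edges, both hypotheses of Theorem~\ref{thm:overlap} follow from one degree bound.

\begin{corollary}\label{cor:pairs}
Consider blocks of any types in which every edge has probability at most $\alpha$. Suppose that every pattern has two edges and that every edge lies in at most $\ell$ patterns. If $8000\alpha\ell\le1$, then the conclusion of Theorem~\ref{thm:overlap} holds.
\end{corollary}

\begin{proof}
We may assume $\ell\ge1$, so $\alpha\le1/200$. Every vertex $v$ has expected degree at most $2$ in $X$. So the sum in (a) is at most $\sum_{f\ni v}20\mu(f)\cdot20\alpha\ell\le800\alpha\ell\le1/10$. The sum in (b) is at most $20\alpha\ell|M|$.
\end{proof}

A \emph{Latin transversal} of an $n\times n$ array is a set of $n$ cells with distinct rows, columns and symbols. A subgraph of an edge-coloured graph is \emph{rainbow} if its edges have distinct colours. A \emph{packing} of two $n$-vertex graphs is a bijection between their vertex sets that maps no edge to an edge.

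\begin{corollary}\label{cor:list}
Each of the following can be sampled exactly uniformly in expected polynomial time, and counted by an FPRAS.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Latin transversals of an $n\times n$ array in which no symbol occurs more than $n/8000$ times.
\item Rainbow perfect matchings of $K_{2n}$, if no colour occurs more than $(2n-1)/8000$ times.
\item Rainbow Hamilton cycles of $K_n$, if no colour occurs more than $(n-1)/16000$ times.
\item Properly coloured Hamilton cycles of $K_n$, if no colour occurs more than $(n-1)/32000$ times at any vertex.
\item Packings of two $n$-vertex graphs whose maximum degrees satisfy $d_1d_2\le n/8000$.
\item Sequences of $s$ edge-disjoint rainbow spanning trees of $K_n$, if no colour occurs more than $b$ times and $s+b\le n/16000$.
\end{enumerate}
\end{corollary}

\begin{proof}
Apply Corollary~\ref{cor:pairs}, ignoring infeasible pairs. For (i) and (ii), use one permutation or matching block and forbid pairs with the same symbol or colour. For (iii) and (iv), use one cycle block, and note that every Hamilton cycle has two orientations. Then $\alpha=1/(n-1)$, and $\ell$ is at most two or four times the stated bound, respectively. For (v), use one permutation block, and forbid the pair $u\mapsto a$, $u'\mapsto a'$ whenever $uu'$ and $aa'$ are edges. Then $\ell\le d_1d_2$. For (vi), use $s$ tree blocks. Forbid equally coloured pairs within a block, and copies of the same edge in different blocks. Then $\alpha=2/n$ and $\ell\le s+b$.
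\end{proof}

Up to the constants, (i), (iii), (v) and (vi) have the hypotheses of the existence theorems in \cite{ES91}, \cite{AFR95}, \cite{SS78} and \cite{HV20}, respectively.

\subsection{Rainbow subgraphs}

Theorem~\ref{thm:overlap} also applies to larger patterns. The next result is a sampling version, for proper colourings, of an embedding theorem of B\"ottcher, Kohayakawa and Procacci \cite{BKP12}.

\begin{corollary}
Let $G$ have $n$ vertices and maximum degree $d$. Let $K_n$ be properly edge-coloured, with no colour used more than $b$ times. If $10\cdot20^4d^2b\le n$, then rainbow embeddings of $G$ in $K_n$ can be sampled exactly uniformly in expected polynomial time, and counted by an FPRAS.
\end{corollary}

\begin{proof}
We may assume $d\ge1$, so $n\ge200$. Use one permutation block, and call its edges cells. A pattern consists of four cells that map two disjoint edges of $G$ to edges of the same colour. A cell lies in at most $dn\cdot b\cdot nd$ patterns. So the sum in (a) is at most $20^4d^2b/n$.

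For (b), count the pairs $(B,F)$ in the definition of $w_M$. Order the two edges of $G$ so that they have $j_1\le j_2$ cells outside $F$. Then $j_1\in\{0,1\}$ and $j_2\in\{1,2\}$. There are at most $|M|dn^{j_1}$ choices for the cells of the first edge. There are then at most $b$ choices for the image of the second edge, and at most $2dn^{j_2-1}$ for its cells. Each pair has weight $(20/n)^{j_1+j_2}$. So the sum in (b) is at most $8\cdot20^3d^2b|M|/n\le|M|/10$.
\end{proof}

\subsection{Hypergraph colourings}

A vertex colouring of a hypergraph is \emph{proper} if no hyperedge is monochromatic.

\begin{corollary}\label{cor:colour}
Let $k\ge2$ and $d\le q^{k/2}/(24k)$. Then proper $q$-colourings of a $k$-uniform hypergraph of maximum degree $d$ can be sampled exactly uniformly in expected polynomial time, and counted by an FPRAS. In particular, this holds if $q\ge48d^{2/k}$.
\end{corollary}

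\begin{proof}
Take one pattern for each hyperedge and each colour. In Theorem~\ref{thm:var} we have $p=q^{-k}$, $\ell=d$ and $\Delta\le kqd$. Hence $12p\Delta\le q^{1-k/2}/2\le1/2$ and $72pk^2\ell^2\le1/8$. For the last statement, note that $(24k)^{2/k}\le48$.
\end{proof}

For even $k,q\ge4$, approximate counting is $\NP$-hard once $d\ge5q^{k/2}$ \cite{GGW23}. So for even $k\ge4$ the number of colours in Corollary~\ref{cor:colour} is optimal up to an absolute constant factor.

\subsection{Hardness}

We finish by showing that the hypotheses have the right order. We use the following result \cite{SS14,GSV16}. If $d\ge3$ and $\lambda>\lambda_c(d):=(d-1)^{d-1}/(d-2)^d$, then the hard-core partition function $\sum_I\lambda^{|I|}$, summed over the independent sets of a $d$-regular graph, has no FPRAS unless $\NP=\RP$. The reduction is the usual one, as in \cite{BGGGS19,GJL19}.

\begin{theorem}\label{thm:hard}
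Unless $\NP=\RP$, there is neither an FPRAS nor an expected polynomial-time exact sampler under any of the following relaxed hypotheses, even if all patterns have size two.
\begin{enumerate}[label=\textup{(\roman*)}]
\item In Theorem~\ref{thm:general}, assume only $pk^2d^2\le64$.
\item In Theorem~\ref{thm:overlap}, keep \textup{(a)} and replace $|M|/10$ in \textup{(b)} by $80|M|$.
\item In Theorem~\ref{thm:var}, assume only $pk^2\ell^2\le64$ and $p\Delta\le\varepsilon$, for any fixed $\varepsilon>0$.
\end{enumerate}
\end{theorem}

\begin{proof}
Fix a large integer $q$, and let $G$ be a $4q$-regular graph. Give each vertex $v$ its own block $K_{q,q}$ with a distinguished edge $f_v$. For (iii), use a variable with $q$ values and a distinguished literal instead. For each edge $uv$ of $G$, forbid $\{f_u,f_v\}$. The probability of avoiding all patterns is $(1-1/q)^{|V(G)|}$ times the hard-core partition function at $\lambda=1/(q-1)$. Moreover,
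\[
\lambda_c(4q)=\frac1{4q-2}\Big(1+\frac1{4q-2}\Big)^{4q-1}\le\frac4{4q-2}<\lambda .
\]
Here $p=q^{-2}$, $k=2$ and $d=\ell=4q$. So $pk^2d^2=pk^2\ell^2=64$ and $p\Delta\le8/q$. The sums in (a) and (b) are at most $1600/q$ and $80|M|$. This rules out an FPRAS in each case.

The bounds persist when patterns are deleted, and adding one pattern back retains at least half of the solutions. So a sampler would give an FPRAS, as in the proof of Theorem~\ref{thm:main}.
\end{proof}

We leave open whether the condition of Theorem~\ref{thm:var}, which is linear in $\Delta$ and quadratic in the number of patterns per edge, suffices for permutations with patterns of every size. We also do not know whether the factor $k^2$ in Theorem~\ref{thm:general} can be removed.

\end{document}
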